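\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\MC}{\mathsf{MaxCut}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\yes}{\mathrm{yes}}
\newcommand{\plog}{\operatorname{polylog}(n)}
\setlist[enumerate]{label=(\arabic*)}

\title{Streaming Max-Cut Beyond the Square-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

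\begin{document}
\maketitle

\begin{abstract}
Fei and Rubinfeld (\textit{arXiv, 2026}) used the Goemans--Williamson semidefinite program to show that bipartiteness can be tested with $O(\log n)$ passes and $O(\sqrt n\log n)$ space. We prove that the guarantee of the semidefinite program itself is out of reach for streaming algorithms. Every $p$-pass, $S$-space algorithm that approximates Max-Cut within a factor $0.87$ has $pS\ge n^{1-o(1)}$, although the factor $0.878$ is achievable in polynomial time. We also prove that testing bipartiteness with any constant tolerance requires $pS\ge n^{1/2+\Omega(1)}$. For ratio $0.87$, and for tolerant testing with a wide gap, the previous bound was $pS=\Omega(\sqrt n)$.

Both results follow from a lower bound for multiparty protocols with unlimited interaction. For detecting a planted bipartition with average degree $q$ and correlation $\lambda$, it gives the exact exponent of the communication cost as the number of players grows. The exponent is $1$ if $q\lambda^4\le1$, and $\log q/(2\log(q\lambda^2))$ otherwise.
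\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

A streaming algorithm must estimate a parameter of a large graph while storing only a small part of it. We study the maximum cut in the multi-pass model.

\begin{definition}
A \emph{$p$-pass, $S$-space streaming algorithm} is a randomized algorithm that reads the edges of a graph $\Gamma$ on the vertex set $[n]$, in a fixed adversarial order, $p$ times. It keeps at most $S$ bits of memory, and its running time is unrestricted.
\end{definition}

\begin{definition}
Let $\val(\Gamma)$ be the largest fraction of the edges of $\Gamma$ cut by a bipartition. An algorithm solves $\MC[c,s]$ if, with probability at least $2/3$, it accepts when $\val(\Gamma)\ge c$ and rejects when $\val(\Gamma)\le s$.
\end{definition}

The two ends of the range of space bounds are understood. With $O_\varepsilon(n\log n)$ bits, sampling edges gives a $(1-\varepsilon)$-approximation. At the other end, Fei, Minzer and Wang~\cite{FMWa,FMWc} proved that beating the trivial ratio $1/2$ requires $pS=\Omega(\sqrt n)$. Their instances have perfect completeness, and for such instances the bound is nearly tight: Fei and Rubinfeld~\cite{FR} solve $\MC[1,1-\varepsilon]$ with $O_\varepsilon(\log n)$ passes and $O_\varepsilon(\sqrt n\log n)$ space, using the random-walk tester of Goldreich and Ron~\cite{GR}.

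Much less is known between $\sqrt n$ and $n$ when logarithmically many passes are allowed (see~\cite[Section~5]{Singer}). The analysis in~\cite{FR} turns random walks into a solution of the semidefinite program (SDP) of Goemans and Williamson~\cite{GW}, and its authors ask whether this connection extends to graphs that are only nearly bipartite. Linear programming is known to describe what can be approximated below $\sqrt n$ space~\cite{FMWb,FMWc}. It is thus natural to ask whether semidefinite programming describes what can be approximated in $n^{1-\Omega(1)}$ space. We show that it does not.

\begin{theorem}\label{thm:GW}
For every sufficiently small constant $\varepsilon>0$, any $p$-pass, $S$-space streaming algorithm for $\MC[\frac23-\varepsilon,\,0.5797]$ has $pS\ge n^{1-o(1)}$, even on simple graphs of bounded degree. In particular, this bound holds for every $0.87$-approximation of Max-Cut.
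\end{theorem}

The SDP value lies between $\val(\Gamma)$ and $\val(\Gamma)/0.87856$~\cite{GW}. So the same bound holds for estimating the SDP value within $\pm0.003$.

Our method passes $\sqrt n$ for \emph{every} gap problem with imperfect completeness. For $q>1$ and $\lambda\in(0,1)$, define
\begin{equation}\label{eq:theta}
\theta(q,\lambda)=\begin{cases}1,&\text{if }q\lambda^4\le1,\\[2pt]
\dfrac{\log q}{2\log(q\lambda^2)},&\text{if }q\lambda^4>1.\end{cases}
\end{equation}
This function is continuous, and $\theta(q,\lambda)\ge\min\{1,\frac12+\frac{\log(1/\lambda)}{\log q}\}>\frac12$.

\begin{theorem}\label{thm:curve}
Fix $\frac12<s<c<1$, and let $q=4\ln2/(2s-1)^2$ and $\lambda=2c-1$. Any $p$-pass, $S$-space streaming algorithm for $\MC[c,s]$ has $pS\ge n^{\theta(q,\lambda)-o(1)}$, even on simple graphs of bounded degree. In particular, for constant $\varepsilon\in(0,\frac14)$:
\begin{enumerate}
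\item $\MC[1-\varepsilon,\frac12+\varepsilon]$ requires $pS\ge n^{1/2+\Omega(\varepsilon/\log(1/\varepsilon))}$;
\item $\MC[\frac12+\varepsilon,\frac12+4\varepsilon^2]$ requires $pS\ge n^{1-o(1)}$.
\end{enumerate}
\end{theorem}

By the first item, no tester with constant tolerance can match the resources of the streaming tester of~\cite{FR}. The second item should be compared with polynomial time, where the SDP solves $\MC[\frac12+\varepsilon,\frac12+\Omega(\varepsilon/\log(1/\varepsilon))]$~\cite{CW}.

\subsection{Discussion: The Exponent}

The following heuristic explains~\eqref{eq:theta}. Take a random graph of average degree $q$ with a hidden bipartition, in which the two ends of an edge have correlation $\pm\lambda$. Explore a ball of radius $r$, which has about $Q=q^r$ vertices. About $Q^2/n$ further edges join two of its leaves. Each closes a cycle of length about $2r$, which carries about $\lambda^{4r}$ bits of evidence that a bipartition was planted. The total evidence $Q^2\lambda^{4r}/n$ cannot reach $1$ before $Q\approx n^{\theta(q,\lambda)}$.

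Our main technical result, Theorem~\ref{thm:main}, says that no communication protocol has a better exponent than this strategy. Proposition~\ref{prop:sharp} shows that the strategy does work. An algorithm that sees the whole graph can detect the bipartition as soon as $q\lambda^2>1$~\cite{Mas,MNS}. The distance between that threshold and $q\lambda^4=1$ is what separates streaming from polynomial time.

\subsection{Discussion: Protocols That Find Cycles}

The lower bounds of~\cite{FMWa,FMWb,FMWc} split what a protocol knows into a set of exposed edges and a pseudorandom remainder. They then use the fact that the exposed edges form a forest. Above $\sqrt n$ bits this is false, since a protocol can expose polynomially many cycles and can choose where to explore based on the cycles it has seen. We start from a similar split, and deal with cycles in three steps.

First, we give a path or cycle of length $\ell$ the weight $w^\ell$, where $w$ is slightly larger than $\lambda$. We show that the edges that close cycles are spread evenly over the exposed graph. This bounds the total weight of its paths, and then of its cycles.

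Second, in the analysis only, we enlarge the exposed graph to a \emph{closure} that contains all short connections between exposed vertices. Any remaining Fourier term of the likelihood ratio consists mostly of long unexposed paths. Hypercontractivity bounds the total contribution of these terms.

Third, we must control the likelihood ratio on the closure. Absolute values are too lossy here, and Parseval's identity does not apply because the closure is chosen adaptively. We replace it with a potential function built from high moments. The potential would lose a polylogarithmic factor each time a cycle is closed. Every cycle is closed by a long path, whose length pays for the loss.

\subsection{Related Work and Open Problems}

For one pass, Kapralov and Krachun~\cite{KK} proved that beating $1/2$ takes $\Omega(n)$ space. For $p$ passes, \cite{FMWc} gives the bound $S\ge n2^{-O(p)}$, which becomes vacuous at $p=\Theta(\log n)$. The same paper proves $pS=\Omega(n)$ for Max-3LIN. With the gadgets of~\cite{TSSW}, that result covers Max-Cut at ratios above $16/17$, where the problem is also NP-hard. To our knowledge, no bound on $pS$ beyond $\Omega(\sqrt n)$ was known for Max-Cut at a ratio achievable in polynomial time.

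In the weaker adjacency-list query model, the ratio $16/17$ is due to Bogdanov, Obata and Trevisan~\cite{BOT}. The query analogue of Theorem~\ref{thm:curve}(1) is due to Yoshida~\cite{Yos11} and Chiplunkar et al.~\cite{CKKMP}. Yoshida~\cite{Yos26} showed that $\widetilde O(\sqrt n)$ queries suffice for tolerance $O(1/\log n)$ when there are $\Omega(n)$ edges. On our instances a query can be answered with $O(\log n)$ bits of communication, so our bounds apply to queries too.

Several of our tools come from earlier work. Lemma~\ref{lem:expose} is the density-restoring partition of G\"o\"os, Pitassi and Watson~\cite{GPW}; decompositions of this kind were brought to streaming Max-Cut by~\cite{FMWa}. The use of hypercontractivity for hidden matchings goes back to~\cite{GKKRW}, and the use of Fourier $\ell_1$ mass to~\cite{KK}. We use noise to remove high Fourier levels, in the spirit of~\cite{HLV}. Closures, and decompositions of sparse graphs into long paths, are familiar from lower bounds for convex hierarchies~\cite{ABLT,BCK}.

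We prove that the exponent is optimal for the planted distributions, not for worst-case graphs. We also make no claim that $0.87$ is the best constant.

\begin{problem}
What is the infimum of the approximation ratios for Max-Cut that require $pS\ge n^{1-o(1)}$? Can the bound in Theorem~\ref{thm:GW} be improved to $\Omega(n)$?
\end{problem}

\section{Preliminaries}

In Section~\ref{sec:game} we define a communication game, state the main theorem, and deduce Theorems~\ref{thm:GW} and~\ref{thm:curve}. Sections~\ref{sec:param} and~\ref{sec:signs} set up the proof.

\paragraph{Notation.}
Logarithms are in base $2$, and ``w.h.p.'' means with probability $1-o(1)$. The letter $C$ denotes a constant that may change from line to line. Constants and asymptotic notation may depend on all fixed parameters, but not on the protocol. We identify a graph with its edge set. We write $V(F)$ for the set of nodes touched by $F$, and $G[U]$ for the set of edges of $G$ inside $U$.

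\subsection{The Communication Game}\label{sec:game}

\begin{definition}\label{def:game}
Fix $k\ge2$, $\alpha>0$, and a distribution $\kappa$ on $\{\pm1\}^k$ with $\kappa(z)=\kappa(-z)>0$ for all $z$. Fix an integer $K\ge\max\{3,2^{k+2}k\alpha\}$, and let $\pi=2k\alpha/K$ and $m=\lfloor n/(2k)\rfloor$.

There are $n$ \emph{variables} and $K$ players. Each player owns $m$ \emph{factors}, and each factor has $k$ numbered \emph{slots}. Independently for each player $i$, a uniformly random injection maps the player's $km$ slots to variables. Let $G_i$ be the resulting set of pairs (slot, variable). We view each pair as an edge between a factor and a variable, and let $G=\bigcup_iG_i$.
\begin{enumerate}
\item In the \emph{no case}, each factor is \emph{active} independently with probability $\pi$.
\item In the \emph{yes case}, a uniform $x\in\{\pm1\}^n$ is drawn. Each factor $a$ is then active independently with probability $\pi2^k\kappa(x_a)$, where $x_a\in\{\pm1\}^k$ lists the values of its variables.
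\end{enumerate}
The input of player $i$ is the set $X_i\subseteq G_i$ of edges at the player's active factors. The players write bits on a shared blackboard, whose contents determine who speaks next.
\end{definition}

The graph $G$ has bounded degree. We will often use the fact that \emph{two edges at the same variable belong to different players}. An \emph{edge set} always means a set $F$ of pairs that can occur in $G$, and $F_i$ denotes the part of $F$ that belongs to player $i$.

\begin{theorem}[Main theorem]\label{thm:main}
Suppose that $q=\alpha k(k-1)>1$, and that $\lambda\in(0,1)$ satisfies $|\E_{z\sim\kappa}[z_iz_j]|\le\lambda$ for all $i\ne j$. Let $\theta=\theta(q,\lambda)$ and fix $\delta\in(0,\frac18)$. If $\Pi$ is the transcript of a deterministic protocol with at most $n^{\theta-4\delta}$ bits, then the laws of $(G,\Pi)$ in the two cases have total variation distance $o(1)$.
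\end{theorem}

The following converse is proved in Appendix~\ref{app:sharp}. It is not needed for the lower bounds.

\begin{proposition}\label{prop:sharp}
Let $k=2$, $q=2\alpha$ and $|\E_\kappa[z_1z_2]|=\lambda$, and suppose $q\lambda^4>1$. For every $\delta>0$ and every sufficiently large constant $K$, some protocol with $n^{\theta(q,\lambda)+\delta}$ bits distinguishes the two cases with advantage $\Omega(1)$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:GW} and~\ref{thm:curve}]
Let $\Gamma$ be the graph on $[n]$ obtained by placing a clique on the variables of each active factor. Its degree is at most $Kk$. It is simple whenever no two factors of $G$ share two variables. This event depends only on $G$. It has probability $\Omega(1)$, because when the $O(n)$ factors are revealed in turn, each violates it with conditional probability $O(1/n)$.

The players can simulate a streaming algorithm on $\Gamma$ with $O(pS)$ bits. Suppose that w.h.p.\ $\val(\Gamma)\ge c$ in the yes case and $\val(\Gamma)\le s$ in the no case. Then the probability that the above event holds and the algorithm accepts differs by $\Omega(1)$ between the two cases. This remains true for some fixing of the algorithm's coins, so Theorem~\ref{thm:main} gives $pS\ge n^{\theta-o(1)}$.

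It remains to compute the values. In both cases the number of active factors is $N=(\alpha+o(1))n$ w.h.p. In the yes case, the law of large numbers, applied to each player, shows that the strings $x_a$ of the active factors have empirical distribution $\kappa+o(1)$. In the no case, condition on the set of active factors, fix a bipartition, and reveal the active factors in turn. Each is a uniform tuple from a set of at least $n/2$ variables. So the sides of its variables are within $O(1/n)$ in total variation of $k$ independent bits with some common mean $t$.

For Theorem~\ref{thm:curve}, take $k=2$ and $\kappa(z)=(1-\lambda z_1z_2)/4$. In the yes case $\val(\Gamma)\ge\frac{1+\lambda}2-o(1)$. In the no case each edge is cut with conditional probability at most $\frac12+O(1/n)$. Azuma's inequality and a union bound over $2^n$ bipartitions give $\val(\Gamma)\le\frac12+\sqrt{(\ln2)/q}+o(1)$ w.h.p. Now take $q$ and $\lambda$ slightly above the values in the theorem and use the continuity of $\theta$.

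For Theorem~\ref{thm:GW}, take $k=4$ and $\alpha=27/4$, so that $q=81$. Let $\kappa$ be uniform on the six balanced strings with probability $1-\varepsilon$, and uniform on all strings otherwise. We may take $\lambda=1/3$, so $\theta=1$. In the yes case $\val(\Gamma)\ge\frac23-\varepsilon$ w.h.p. For the no case, let $Y\in\{0,3,4\}$ be the number of edges of $K_4$ cut by independent bits of mean $t$, and let $u=t(1-t)\le\frac14$. Both $\P[Y\ge3]=4u-2u^2$ and $\P[Y=4]=6u^2$ increase with $u$. Hence
\[
\E\big[(5/3)^Y\big]\le\tfrac38\left(\tfrac53\right)^4+\tfrac12\left(\tfrac53\right)^3+\tfrac18=\tfrac{16}3 .
\]
By Markov's inequality and a union bound, w.h.p.
\[
\val(\Gamma)\le\frac{\ln(16/3)+\frac4{27}\ln2}{6\ln(5/3)}+o(1)=0.57967\ldots+o(1).
\]
Finally, $0.5797/(2/3)<0.87$.
\end{proof}

\subsection{Parameters and Typical Graphs}\label{sec:param}

For the proof of Theorem~\ref{thm:main}, pad the protocol so that it sends exactly $T=\lfloor n^{\theta-4\delta}\rfloor$ bits. Let
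\[
\sigma=n^{\theta-3\delta},\qquad M=n^{1-\delta},\qquad\rho=(\log n)^{-1/2},\qquad L=\lceil(\log n)^{1/4}\rceil .
\]
Fix $\beta\in(1/\theta,2)$ close enough to $1/\theta$ that $\sigma^\beta\le n^{1-2\delta}$. By~\eqref{eq:theta} we have $\lambda\le q^{1/(4\theta)-1/2}<q^{\beta/4-1/2}$. We can therefore fix constants $g>\sqrt q$ and $w$ such that
\begin{equation}\label{eq:w}
\lambda<w<w_0<1,\qquad\text{where }w_0=g^{\beta/2-1}.
\end{equation}

Call $G$ \emph{sparse} if $|G[U]|\le(1+\rho/2)|U|$ for every set $U$ of at most $2M$ nodes. The next two lemmas are standard, and are proved in Appendix~\ref{app:basic}.

\begin{lemma}\label{lem:count}
Let $1\le\ell\le n/2$. A given set of at most $2\ell$ nodes contains at most $(C\ell)^\ell$ edge sets of size $\ell$. For $v\le2\ell$, at most $C^\ell(n/\ell)^v\ell^\ell$ edge sets of size $\ell$ have at most $v$ nodes.
\end{lemma}

\begin{lemma}\label{lem:typical}
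In the no case, w.h.p.\ $G$ is sparse, and every ball of radius $a$ in the active graph $\bigcup_iX_i$ has $O(g^a\log^2n)$ nodes, for all $a$ with $g^a\le\sigma$.
\end{lemma}

\subsection{Hidden Signs}\label{sec:signs}

We generate the inputs through auxiliary signs that the players do not see. Fix $\xi>0$ so small that $\lambda_0=\lambda/(1-\xi)<w$ and $\kappa=(1-\xi)\kappa_0+\xi2^{-k}$ for a distribution $\kappa_0$. Then $\kappa_0$ is invariant under negation, and its pairwise correlations are at most $\lambda_0$ in absolute value.

Give each factor $a$ a string $y_a\in\{\pm1\}^k$, with one sign for each slot and hence for each edge of $G$. In the no case $y$ is uniform. In the yes case $y_a$ is the coordinatewise product of $x_a$ and an independent sample from $\kappa_0$. In both cases, make $a$ active with probability
\[
\varphi(y_a)=\pi\xi+\pi(1-\xi)2^k\cdot\one[y_a=(1,\dots,1)]\in[\pi\xi,\tfrac12].
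\]
This reproduces Definition~\ref{def:game}, and the two cases now differ only in the law of $y$.

Write $y^F$ for the product of the signs on $F$. Given $G$, the density of $y$ in the yes case with respect to the uniform measure is
\begin{equation}\label{eq:Z}
Z(y)=\E_x\prod_a2^k\kappa_0(x_ay_a)=1+\sum_{F\subseteq G}\omega(F)y^F .
\end{equation}
Here $\omega(F)=0$ unless $F$ is nonempty and \emph{even}, meaning that all its degrees are even. For such $F$, the coefficient $\omega(F)$ is the product, over the factors, of the moment of $\kappa_0$ on the slots that $F$ uses. In particular,
\begin{equation}\label{eq:omega}
|\omega(F)|\le\lambda_0^{\#\{\text{factors of degree 2 in }F\}} .
\end{equation}
The slots of a player go to distinct variables. So, given $G$, the signs of any single player are uniform in the yes case as well.

For a function $f$ of the signs and a set $F$ of slots or edges, let $\partial_Ff$ be the average of $y^Ff(y)$ over the signs in $F$. Norms of functions of $y$, and the symbol $\E_y$, refer to the uniform measure.

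We use the following consequence of the General Hypercontractivity Theorem~\cite[Chapter~10]{OD}.

\begin{theorem}\label{thm:hyper}
Consider a product measure on $\{0,1\}^m$ in which each coordinate takes each value with probability at least $\mu$. For $h:\{0,1\}^m\to\{0,1\}$, $j\ge1$ and $r>2$, the coefficients of $h$ in the orthonormal Fourier basis satisfy $\sum_{|I|=j}\widehat h(I)^2\le(r/\mu)^j(\E h)^{2-2/r}$.
\end{theorem}

\section{Proof of Main Result}

The proof has five steps, in Sections~\ref{sec:expose} to~\ref{sec:potential}, which we combine in Section~\ref{sec:conclude}. All probabilities refer to the no case unless marked otherwise.

\subsection{Exposing Factors}\label{sec:expose}

We first let the players reveal the factors that their messages have made too predictable.

\begin{lemma}\label{lem:expose}
One can append a message from the speaker to each bit of the protocol so that the transcript $\Pi_t$ after $t$ steps specifies sets $A_1,\dots,A_K$ and an edge set $H_t$ with the following properties.
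\begin{enumerate}
\item $\Pi_t$ occurs if and only if $X_i\in A_i$ for all $i$. The set $H_t$ consists of all edges of certain active factors, called \emph{exposed}. We have $H_0=\emptyset$ and $H_{t-1}\subseteq H_t$, and $H_t\setminus H_{t-1}$ belongs to the speaker of step $t$.
\item For every edge set $F$ disjoint from $H_t$,
\begin{equation}\label{eq:spread}
\P[F\subseteq G\mid\Pi_t]\le(C/n)^{|F|}.
\end{equation}
\item W.h.p.\ $\Pi_T$ is \emph{light}, meaning that it has probability at least $2^{-\sigma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an edge set \emph{full} if it uses all $k$ slots of each factor it touches. Let $H^{(i)}$ be the set of currently exposed edges of player $i$. We maintain the bound $\P[F\subseteq X_i\mid X_i\in A_i]\le(4/n)^{|F|}$ for all full $F$ disjoint from $H^{(i)}$. It holds initially, since for such $F$ we always have
\begin{equation}\label{eq:prior}
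\P[F\subseteq X_i\mid H^{(i)}\subseteq X_i]\le(2/n)^{|F|}.
\end{equation}

After player $i$ sends a bit, let $R_1$ be the set of that player's inputs consistent with the transcript. For $j=1,2,\dots$, while $R_j\neq\emptyset$, choose a maximal full set $F^j$, disjoint from $H^{(i)}$ and possibly empty, with $\P[F^j\subseteq X_i\mid X_i\in R_j]\ge(4/n)^{|F^j|}$. The $j$th part consists of the inputs in $R_j$ that contain $F^j$, and $R_{j+1}$ consists of the rest of $R_j$. The player announces the index $j$ of the part containing $X_i$, and $F^j$ becomes exposed. Maximality restores the bound, and (1) holds.

For (2), summing over the ways of completing $F$ to a full set gives $\P[F\subseteq X_i\mid X_i\in A_i]\le(4^k/n)^{|F|}$ for every $F$ disjoint from $H^{(i)}$. Given $X_i$, the inactive slots are mapped by a uniform injection into the unused variables. Summing over the active part of $F$ gives $\P[F\subseteq G_i\mid X_i\in A_i]\le((4^k+2)/n)^{|F|}$. The players are independent given $\Pi_t$, so~\eqref{eq:spread} follows.

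For (3), let $\Delta_i=-\log\P[X_i\in A_i\mid H^{(i)}\subseteq X_i]\ge0$. Sending a bit raises $\Delta_i$ by at most $1$ in expectation. By~\eqref{eq:prior}, announcing $j$ raises it by at most $\log(\P[R_1]/\P[R_j])-|F^j|$. The expectation of this logarithm is at most $\int_0^1\log(1/u)\,du<2$. Hence $\E[|H_T|+\sum_i\Delta_i]\le3T$ at the end. Since $\P[H^{(i)}\subseteq X_i]\ge(\pi/n)^{|H^{(i)}|}$, we get $\E\log(1/\P[\Pi_T])=O(T\log n)=o(\sigma)$. Markov's inequality gives (3).
\end{proof}

It suffices to prove Theorem~\ref{thm:main} for the refined transcript $\Pi_T$. Let $W_t=V(H_t)$, and note that $G[W_t]=H_t$. Every prefix of a light transcript is light. If $\Pi_t$ is light, then $2^{-\sigma}\le(2/n)^{|H_t|}$, so $|W_t|\le\sigma$.

We often use~\eqref{eq:spread} in the following form. Given $\Pi_t$ and any $r$ pairs of distinct variables,
\begin{equation}\label{eq:pairs}
\E\big[\#\{(a_1,\dots,a_r)\text{ distinct unexposed factors}:a_j\text{ contains the }j\text{th pair}\}\big]\le(C/n)^r .
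\end{equation}
Indeed, there are $O(n)$ choices for each factor and its two slots, and each edge costs $C/n$.

\subsection{Paths in the Exposed Graph}\label{sec:paths}

Give a path or cycle with $\ell$ edges the \emph{weight} $w^\ell$. Let $\Psi_t$ be the total weight of the directed simple paths in $H_t$, including those with a single node. In this subsection we show that $\Psi_T\le M$ w.h.p. This is the step that determines the exponent $\theta$.

A factor exposed at step $t$ is \emph{colliding} if at least two of its variables lie in $W_{t-1}$. We first show that a protocol cannot concentrate collisions on a small set of its choice.

\begin{lemma}\label{lem:share}
Let $Q_t\subseteq W_t$ be increasing sets of variables, with $Q_t$ determined by $\Pi_t$, and let $b>0$. Call a time $t$ \emph{live} if $\Pi_t$ is light and $|Q_t|\le b$. Let $N$ be the number of colliding factors that, for some live $t$, are exposed at step $t+1$ and contain a variable of $Q_t$. With $\mu=Cb\sigma/n$, we have
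\[
\E N\le\mu\qquad\text{and}\qquad\P[N>(\mu+1)\log^5n]\le n^{-10}.
\]
\end{lemma}

\begin{proof}
Let $N_t$ be the count after step $t$. The live times form an initial segment. During them, the set of pairs of distinct variables in $Q_t\times W_t$ increases and has size at most $b\sigma$. Fix a time $t_0$. Each factor counted after $t_0$ contains such a pair, and is unexposed at the first time $t\ge t_0$ at which the pair is in the set. Applying~\eqref{eq:pairs} to each pair at that time gives $\E[N-N_{t_0}\mid\Pi_{t_0}]\le\mu$. Taking $t_0=0$ proves the first claim.

Let $j=\lceil6\mu+\log^2n\rceil$. By~\eqref{eq:pairs}, a given step raises the count by $j$ or more with probability at most $\mu^j/j!\le2^{-j}$. Divide time into phases, ending a phase as soon as the count has grown by at least $2\mu$ within it. By Markov's inequality, each phase is completed with conditional probability at most $1/2$. So, except with probability $O(T2^{-\log^2n})$, there are at most $\log^2n+1$ phases, and each adds at most $2\mu+j$.
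\end{proof}

\begin{lemma}\label{lem:clump}
There is a constant $R$ such that, w.h.p., every path of length at most $L$ in $H_T$ contains at most $R$ colliding factors.
\end{lemma}

\begin{proof}
We work on the event that $\Pi_T$ is light, and use that $\sigma/n\le n^{-3\delta}$ and that balls of radius $L$ have $n^{o(1)}$ nodes.

Let $Q^0_t$ be the set of variables in $W_t$. A colliding factor exposed at step $t$ \emph{reaches level $j+1$} if it contains a variable of $Q_{t-1}^j$. Let $Q^{j+1}_t$ be the set of variables within distance $L$ in $H_t$ of a factor that reaches level $j+1$. By Lemma~\ref{lem:share}, Markov's inequality and induction on $j$, w.h.p.\ $|Q^j_T|\le\sigma n^{-j\delta}$ for all $j\le j_0=\lceil1/\delta\rceil$. So no factor reaches level $j_0$.

Let $r=\lceil3/\delta\rceil$. A \emph{chain} at time $t$ is a sequence of $r$ distinct unexposed factors, the $i$th of which contains distinct variables $u_i,v_i\in W_t$, such that $u_{i+1}$ is within distance $L$ of $v_i$ in $H_t$. By~\eqref{eq:pairs}, given a light $\Pi_t$, the expected number of chains is at most $\sigma(\sigma n^{o(1)}/n)^r\le n^{-5}$. So w.h.p.\ there is never a chain.

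We claim that a path of length at most $L$ with at least $(r+2)^j$ colliding factors contains one that reaches level $j+1$. The lemma then follows with $R=(r+2)^{j_0}$. The case $j=0$ is immediate. For $j\ge1$, trim the path so that both ends are colliding factors. Let $t$ be the last step at which one of its factors is exposed, and call the factors exposed at that step \emph{late}.

Late factors belong to one player, so they share no variable. Hence all variables on the path lie in $W_{t-1}$, and all late factors on it are colliding. As there is no chain, at most $r-1$ of them are interior to the path. Deleting the late factors, of which there are at most $r+1$, leaves at most $r$ subpaths of $H_{t-1}$. One of these has at least $(r+2)^{j-1}$ colliding factors. By induction it contains a factor that reaches level $j$. A late factor adjacent to this subpath then reaches level $j+1$.
\end{proof}

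\begin{lemma}\label{lem:paths}
W.h.p.\ $\Psi_T\le\sigma^\beta\plog\le M$.
\end{lemma}

\begin{proof}
Call an edge a \emph{link} if it joins a colliding factor, exposed at some step $t$, to a variable of $W_{t-1}$. The other edges of $H_T$ form a rooted forest. The parent of a variable is the first exposed factor containing it. The parent of a non-colliding factor exposed at step $t$ is its variable in $W_{t-1}$, if it has one. Colliding factors are roots. The ancestors of a node are determined as soon as it enters $W_t$.

Since $1<\beta<2$, we have $\min\{g^a,\sigma\}\le g^{a(2-\beta)}\sigma^{\beta-1}=w_0^{-2a}\sigma^{\beta-1}$. By Lemma~\ref{lem:typical}, w.h.p.\ every node has at most $w_0^{-2a}\sigma^{\beta-1}\plog$ descendants at depth $a$ below it, for every $a$. Apply Lemma~\ref{lem:share} to the variables among these descendants, and take a union bound over the $O(n^2)$ choices of a node and a depth. W.h.p., the number of link ends at depth $a$ below any node is at most
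\begin{equation}\label{eq:linkends}
\big(w_0^{-2a}\sigma^\beta/n+1\big)\plog\le w_0^{-2a}\plog .
\end{equation}
Link ends at factors occur only for $a=0$, and add at most $k$.

Let $J$ be the adjacency matrix of the links, indexed by $W_T$. Let $D_a(u,v)=1$ if $v$ is the $a$th ancestor of $u$, and $D_a(u,v)=0$ otherwise. The vector $D_a^\top\one$ counts descendants, and its entries sum to at most $\sigma$. By~\eqref{eq:linkends}, the row sums of $D_b^\top JD_a$ are at most $w_0^{-2b}\plog$, and its column sums are at most $w_0^{-2a}\plog$. Therefore
\[
\|D_a^\top\one\|_2\le w_0^{-a}\sigma^{\beta/2}\plog,\qquad\|D_b^\top JD_a\|_{2\to2}\le w_0^{-a-b}\plog .
\]

A path of length $\ell$ with $r$ links consists of $r+1$ forest paths. Say that the $i$th goes up $a_i$ steps and then down $b_i$ steps. The number of paths with a given pattern $(a_0,b_0,\dots,a_r,b_r)$ is at most
\[
(D_{a_0}^\top\one)^\top(D_{b_0}^\top JD_{a_1})\cdots(D_{b_{r-1}}^\top JD_{a_r})(D_{b_r}^\top\one)\le\sigma^\beta w_0^{-\ell}(\log n)^{O(r+1)} .
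\]
There are $\binom{\ell+r+1}{2r+1}\le L^{2r+1}(1+1/L)^{2\ell+1}$ patterns, and $r=O(1+\ell/L)$ by Lemma~\ref{lem:clump}. So the number of paths of length $\ell$ is at most $\sigma^\beta w_0^{-\ell}(\log n)^{O(1+\ell/L)}$. Multiply by $w^\ell$ and sum over $\ell$. The sum is geometric, because $w<w_0$ and $(\log n)^{1/L}=1+o(1)$.
\end{proof}

\subsection{The Closure and Its Cycles}\label{sec:closure}

Suppose that $G$ is sparse and $|W|\le\sigma$. Among the node sets $U\supseteq W$ with $|U|\le2M$, consider those that maximize
\[
\psi(U)=(1-\rho)|G[U]|-|U|.
\]
Sparsity gives $\psi(U)\le-\rho|U|/2$, while $\psi(W)\ge-|W|$. So every maximizer has at most $2|W|/\rho\le M$ nodes. Since $\psi(U\cup U')+\psi(U\cap U')\ge\psi(U)+\psi(U')$, the union of two maximizers is a maximizer. Let $\cl(W)$ be the largest one.

\begin{definition}
A nonempty edge set $F$ is \emph{thin} if $|V(F)|\le(1+\rho)|F|$ and no player owns more than $\frac23|F|$ of its edges.
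\end{definition}

\begin{lemma}\label{lem:closure}
Let $U=\cl(W)$.
\begin{enumerate}
\item If $W\subseteq W'$ and $|W'|\le\sigma$, then $U\subseteq\cl(W')$.
\item If $X\subseteq U\setminus W$ and $J$ is the set of edges of $G[U]$ touching $X$, then $|X|\le(1-\rho)|J|$.
\item Let $F\subseteq G\setminus G[U]$ be nonempty. Suppose that $N=V(F)\setminus U$ has at most $M$ nodes, each of degree at least $2$ in $F$. Then $F$ is thin, and the number $b$ of edge ends of $F$ in $U$ satisfies
\begin{equation}\label{eq:ends}
b+\sum_{v\in N}(\deg_F(v)-2)<2\rho|F|.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $U'=\cl(W')$. We have $\psi(U\cap U')\le\psi(U)$, hence $\psi(U\cup U')\ge\psi(U')$, and so $U\subseteq U'$. Item (2) restates $\psi(U\setminus X)\le\psi(U)$.

For (3), the set $N$ is nonempty, so $\psi(U\cup N)<\psi(U)$ and $|N|>(1-\rho)|F|$. The left side of~\eqref{eq:ends} equals $2|F|-2|N|$, which proves the inequality. It follows that $|V(F)|\le|N|+b\le|F|+b/2\le(1+\rho)|F|$. At each variable in $N$, a given player owns at most half of the edges of $F$. So that player owns at most $(|F|+b)/2\le\frac23|F|$ edges in all.
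\end{proof}

When $G$ is sparse and $\Pi_t$ is light, let $U_t=\cl(W_t)$ and $E_t=G[U_t]$. These sets are determined by $(G,\Pi_t)$ and increase with $t$. We have $E_0=\emptyset$, $H_t\subseteq E_t$ and $|E_t|\le2M$. The closure is never announced, so the players remain independent given $\Pi_t$.

\begin{lemma}\label{lem:cycles}
W.h.p.\ the cycles in $E_T$ have total weight at most $w^{2L}$. In particular, none has length at most $L$.
\end{lemma}

\begin{proof}
We bound the expected weight on the event that $G$ is sparse, $\Pi_T$ is light and $\Psi_T\le M$.

\emph{Cycles in $H_T$.} Every cycle has factors of at least two players. Assign a cycle in $H_T$ to the first step $t$ after which its unexposed factors belong to at most one player. Only one player speaks in a step, so $r\ge1$ unexposed factors remain. Deleting them leaves $r$ paths in $H_t$, one of which is not in $H_{t-1}$. By~\eqref{eq:pairs}, given $\Pi_t$ with $\Psi_t\le M$, the expected weight assigned to step $t$ is at most
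\[
\sum_{r\ge1}(C/n)^r(\Psi_t-\Psi_{t-1})\Psi_t^{r-1}=O\big((\Psi_t-\Psi_{t-1})/n\big).
\]
The sum over the steps with $\Psi_t\le M$ telescopes to $O(M/n)$.

\emph{Other cycles.} Condition on $\Pi_T$. For a cycle in $E_T$ that is not in $H_T$, let $X$ be the union of the components induced on $U_T\setminus W_T$ that it meets. Let $J$ be the set of edges of $E_T$ touching $X$, and put $v=|X|$ and $\ell=|J|\le2M$. The set $J$ is disjoint from $H_T$, and $v\le(1-\rho)\ell$ by Lemma~\ref{lem:closure}(2).

Deleting $X$ from the cycle leaves $r\ge0$ disjoint paths in $H_T$. Let $u$ be the number of nodes in $V(J)\cap W_T$ that are not ends of these paths. If we identify the two ends of each path, then $J$ becomes a connected multigraph on $v+u+r$ nodes that contains a cycle. Hence $v+u+r\le\ell$.

To enumerate the possibilities, choose $X$, the $u$ further nodes, the set of $r$ paths, the set $J$, and the subset of $J$ that lies on the cycle. We use Lemma~\ref{lem:count}, the bound~\eqref{eq:spread}, and the inequality $1/a!\le e^\ell\ell^{-a}$. The expected weight for given $(\ell,v,u,r)$ is at most
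\[
\frac{(Kn)^v}{v!}\cdot\frac{M^u}{u!}\cdot\frac{M^r}{r!}\cdot(C\ell)^\ell2^\ell\Big(\frac Cn\Big)^\ell
\le C^\ell\Big(\frac n\ell\Big)^v\Big(\frac{2M}\ell\Big)^{\ell-v}\Big(\frac\ell n\Big)^\ell
\le\Big(C\,(2M/n)^\rho\Big)^\ell .
\]
Summing over all parameters gives $2^{-\Omega(\sqrt{\log n})}$.

Both contributions are $o(w^{2L})$, and Markov's inequality finishes the proof.
\end{proof}

\subsection{Thin Sets Are Invisible}\label{sec:thin}

Fix a light transcript $\Pi_t$, with sets $A_1,\dots,A_K$. Given $G$, let $f_i(y)=\P[X_i\in A_i\mid G,y]$. This depends only on $G_i$ and the signs of player $i$. In both the yes case and the no case, the probability of $\Pi_t$ given $(G,y)$ is $f(y)=\prod_if_i(y)$. For an edge set $F$ of player $i$, define
\[
P_i(F)=\P[F\subseteq G_i\mid X_i\in A_i],\qquad
B_i(F)=\frac{\E_{G_i}\big[\one[F\subseteq G_i]\cdot\|\partial_Ff_i\|_1\big]}{\P[X_i\in A_i]}\le P_i(F).
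\]
Thus $B_i(F)$ measures how much the transcript says about the parity $y^F$. The next lemma shows that almost nothing is known about the parities of thin sets, even if one player reveals everything.

\begin{lemma}\label{lem:thin}
Let $\gamma=\delta/(7kK)$. For every player $i$ and every $1\le\ell\le2M$,
\[
\sum_FP_i(F_i)\prod_{j\ne i}B_j(F_j)\le n^{-\gamma\ell},
\]
where the sum is over the thin sets $F$ of size $\ell$ that are disjoint from $H_t$.
\end{lemma}

\begin{proof}
We first bound an average of $B_j$. Fix $G_j$, and let $h:\{0,1\}^m\to\{0,1\}$ indicate the choices of active factors for which $X_j\in A_j$. Extend $h$ multilinearly, so that $f_j(y)=h(\varphi(y))$, where $\varphi(y)=(\varphi(y_a))_a$. Let $h_I$ be the mixed partial derivative of $h$ in the coordinates $I$. If a set $Q$ of slots meets exactly the factors in $I$, then $|\partial_Qf_j(y)|\le|h_I(\varphi(y))|$. This is because $h$ is affine in each $\varphi(y_a)$, and $|\varphi|\le1$.

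Under the product measure with means $\varphi(y)$, the function $h$ has mean $f_j(y)$, and its Fourier coefficient at $I$ is $h_I(\varphi(y))\prod_{a\in I}\sqrt{\varphi(y_a)(1-\varphi(y_a))}$. For $1\le d\le2M$, apply Theorem~\ref{thm:hyper} with $r=2+\sigma/d$. By Cauchy--Schwarz and $\binom md\ge(m/d)^d$, a uniform set $I$ of size $d$ satisfies
\[
\E_I|h_I(\varphi(y))|\le(Crd/n)^{d/2}f_j(y)^{1-1/r}\le(CM/n)^{d/2}f_j(y)^{1-1/r}.
\]
Since $\P[X_j\in A_j]\ge2^{-\sigma}$, Jensen's inequality gives $\E_{G_j,y}[f_j^{1-1/r}]\le2^d\,\P[X_j\in A_j]$.

Now let $F_j$ be an edge set of size at most $2M$ that touches $d\ge|F_j|/k$ factors. Let $\overline B_j(F_j)$ be the average of $B_j$ over the images of $F_j$ under all permutations of the variables and of the factors of player $j$. For each set $Q$ of slots, at least $(n/2)^{|Q|}$ edge sets use exactly these slots, and their $B_j$-values sum to $\E_{G_j}\|\partial_Qf_j\|_1/\P[X_j\in A_j]$. Therefore
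\begin{equation}\label{eq:avg}
\overline B_j(F_j)\le(CM/n)^{|F_j|/(2k)}(2/n)^{|F_j|}.
\end{equation}

In a thin set of size $\ell$, some player $j\ne i$ owns at least $\ell/(3K)$ edges. Let $\mathcal F_j$ be the family of all thin sets of size $\ell$ in which player $j$ owns that many. Bounding the terms of all other players by~\eqref{eq:spread}, we see that the sum in the lemma is at most
\[
\sum_{j\ne i}\sum_{F\in\mathcal F_j}B_j(F_j)(C/n)^{\ell-|F_j|}.
\]
The family $\mathcal F_j$ is invariant under the above permutations, so we may replace $B_j$ by $\overline B_j$. Lemma~\ref{lem:count} gives $|\mathcal F_j|\le C^\ell n^{(1+\rho)\ell}$. By~\eqref{eq:avg}, the total is at most $\big(Cn^{\rho-\delta/(6kK)}\big)^\ell\le n^{-\gamma\ell}$.
\end{proof}

\subsection{The Likelihood Ratio on the Closure}\label{sec:potential}

For $E\subseteq G$, let $Z_E(y)=1+\sum_{F\subseteq E}\omega(F)y^F$. This is the density of the signs on $E$ in the yes case. We now show that $Z_{E_T}(y)$ is close to $1$, although $E_T$ depends on $y$.

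Let $\eta=\sqrt{w/\lambda_0}>1$, $\nu=\lceil\log^2n\rceil$ and $\zeta=\eta^{-(\nu-1)/2}$. For $F\subseteq G\setminus E$, define
\[
z_E(F)=\sum_{F'\subseteq E}\omega(F\cup F')y^{F'},\qquad
v_E(F)=\sum_{F'\subseteq E}\omega(F\cup F')^2\eta^{|F'|},\qquad
Y_E(F)=\frac{z_E(F)^{2\nu}}{v_E(F)^{\nu-1}},
\]
with $0/0=0$. Our potential is
\[
\Phi_E=\sum_{F\subseteq G\setminus E}\zeta^{|F|}Y_E(F).
\]
It depends only on $G$, $E$ and the signs on $E$. Initially $\Phi_\emptyset\le(1+\zeta)^{|G|}-1=o(1)$.

Call $D\subseteq G\setminus E$ an \emph{extension} of $E$ if it is either a single edge with an end outside $V(E)$, or a path of length $L$ whose interior nodes are outside $V(E)$.

\begin{lemma}\label{lem:step}
If $D$ is an extension of $E$, then the average of $\Phi_{E\cup D}$ over uniform signs on $D$ is at most $\Phi_E$.
\end{lemma}

\begin{proof}
Fix $F\subseteq G\setminus(E\cup D)$. It suffices to show that the average of $Y_{E\cup D}(F)$ is at most $\sum_{Q\subseteq D}\zeta^{|Q|}Y_E(F\cup Q)$. We have
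\[
z_{E\cup D}(F)=\sum_{Q\subseteq D}y^Qz_E(F\cup Q),\qquad v_{E\cup D}(F)=\sum_{Q\subseteq D}\eta^{|Q|}v_E(F\cup Q).
\]
The terms of $Q$ vanish unless $F\cup Q$ has even degree at every node outside $V(E)$. If at most one set $Q$ satisfies this condition, the claim follows from $\eta^{-(\nu-1)}=\zeta^2\le\zeta$. Otherwise $D$ is a path, and there are exactly two such sets $Q$ and $Q'$, which are complementary in $D$. Say $|Q'|\ge L/2$.

For a uniform sign $\epsilon$, comparing binomial coefficients gives $\E(a+\epsilon b)^{2\nu}\le(a^2+2\nu b^2)^\nu$. H\"older's inequality gives $(a_1+a_2)^\nu/(b_1+b_2)^{\nu-1}\le a_1^\nu/b_1^{\nu-1}+a_2^\nu/b_2^{\nu-1}$ for nonnegative numbers. So the average of $Y_{E\cup D}(F)$ is at most
\[
\zeta^{2|Q|}Y_E(F\cup Q)+(2\nu)^\nu\zeta^{2|Q'|}Y_E(F\cup Q').
\]
Finally, $(2\nu)^\nu\zeta^{L/2}\le1$ because $\log\nu=o(L)$.
\end{proof}

\begin{lemma}\label{lem:ratio}
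There is $\tau=o(1)$ such that w.h.p.\ $|Z_{E_T}(y)-1|\le\tau$.
\end{lemma}

\begin{proof}
Call $t$ \emph{good} if $G$ is sparse, $\Pi_t$ is light, and $E_t$ has no cycle of length at most $L$. This event is determined by $(G,\Pi_t)$, and it implies that $t-1$ is good. By Lemma~\ref{lem:cycles}, $T$ is good w.h.p. For a good $t\ge1$, call the edges in $E_t\setminus E_{t-1}$ and the nodes in $U_t\setminus U_{t-1}$ \emph{new}.

\emph{The new edges can be added by extensions.} Let $F$ be a nonempty set of new edges in which no new node has degree $1$. We claim that $F$ contains a path of length $L$ whose interior nodes are new and have degree $2$ in $F$. Call a node of $F$ \emph{special} if it is not new or has degree at least $3$. By~\eqref{eq:ends} with $U=U_{t-1}$, fewer than $6\rho|F|$ edge ends lie at special nodes. A component without special nodes is a cycle of length more than $L$, and contains the required path. If there is no such component, then cutting $F$ at its special nodes gives fewer than $3\rho|F|$ segments. One of them has length more than $1/(3\rho)>L$, which proves the claim.

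We can thus delete all new edges by repeatedly removing either an edge at a new node of degree $1$ or a path of this kind. In reverse order, these removals are extensions. By Lemma~\ref{lem:step}, the average of $\Phi_{E_t}$ over uniform signs on the new edges is at most $\Phi_{E_{t-1}}$.

\emph{Only certain parities matter.} Flipping the signs of all edges of $E_t$ at a new node $u$ multiplies $z_{E_t}(F)$ by $(-1)^{\deg_F(u)}$, and so preserves $\Phi_{E_t}$. Let $\mathcal C_t$ be the family of sets of new edges that have even degree at every new node. Over $\mathbb F_2$, this is the orthogonal complement of the span of the flips. Hence $\Phi_{E_t}$ depends on the new signs only through $(y^F)_{F\in\mathcal C_t}$.

Condition on $G$, $\Pi_t$ and the signs on $E_{t-1}$. By Fourier inversion, the total variation distance between the law of this vector and its law under uniform signs is at most
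\[
\epsilon_t=\sum_{\emptyset\ne F\in\mathcal C_t}\big|\E[y^F\mid G,\Pi_t,y_{E_{t-1}}]\big|.
\]
Since $\min\{\cdot,1\}$ is concave and increasing, we obtain
\begin{equation}\label{eq:super}
\E\big[\one[t\text{ good}]\min\{\Phi_{E_t},1\}\big]\le\E\big[\one[t-1\text{ good}]\min\{\Phi_{E_{t-1}},1\}\big]+\E\big[\one[t\text{ good}]\,\epsilon_t\big].
\end{equation}

\emph{These parities are nearly uniform.} Each nonempty $F\in\mathcal C_t$ is disjoint from $H_{t-1}$. It is thin by Lemma~\ref{lem:closure}(3), and $L\le|F|\le2M$ by the claim above. Given $G$, the contribution of a transcript $\Pi_t$ and a set $F\in\mathcal C_t$ to the expectation of $\epsilon_t$ is at most $\|\partial_Ff\|_1=\prod_j\|\partial_{F_j}f_j\|_1$, where $f$ is the likelihood of $\Pi_t$.

Let $i$ be the speaker of step $t$. Bound $\|\partial_{F_i}f_i\|_1$ by $\|f_i\|_1$, and extend the sum to all thin $F\subseteq G\setminus H_{t-1}$ with $L\le|F|\le2M$. Now sum over the continuations $\Pi_t$ of a fixed light $\Pi_{t-1}$. The functions $f_j$ with $j\ne i$ are those of $\Pi_{t-1}$, and the norms $\|f_i\|_1$ add up to the corresponding norm for $\Pi_{t-1}$. Averaging over $G$ leaves $\P[\Pi_{t-1}]$ times the sums in Lemma~\ref{lem:thin}. Therefore
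\[
\E\big[\one[t\text{ good}]\,\epsilon_t\big]\le\sum_{\ell\ge L}n^{-\gamma\ell}\le n^{-2}.
\]
Summing~\eqref{eq:super} over $t$ shows that $\Phi_{E_T}<1$ w.h.p. In that case $Y_{E_T}(\emptyset)<1$, that is,
\begin{equation}\label{eq:zv}
|Z_{E_T}(y)-1|^{2\nu}\le v_{E_T}(\emptyset)^{\nu-1}.
\end{equation}

\emph{The right side of~\eqref{eq:zv} is small.} Let $F\subseteq E_T$ be even. By sparsity, the number of its edges at factors of degree at least $4$ is at most
\[
2\sum_{u\in V(F)}(\deg_F(u)-2)=4(|F|-|V(F)|)\le2\rho|F|.
\]
So~\eqref{eq:omega} gives $\omega(F)^2\eta^{|F|}\le(\lambda_0^{1-2\rho}\eta)^{|F|}\le w^{|F|}$. Every even set is an edge-disjoint union of cycles. By Lemma~\ref{lem:cycles}, w.h.p.
\[
v_{E_T}(\emptyset)\le\prod_{\text{cycles }O\subseteq E_T}\big(1+w^{|O|}\big)-1\le\exp(w^{2L})-1=o(1).\qedhere
\]
\end{proof}

\subsection{Concluding the Proof}\label{sec:conclude}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
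Fix a sparse $G$ and a light transcript $\Pi_T$, with likelihood $f=\prod_if_i$. Let $E=E_T$ and $\chi(y)=\one[|Z_E(y)-1|\le\tau]$. The function $\chi$ depends only on the signs on $E$. Since $Z$ and $f$ are nonnegative,
\[
\P_\yes[\Pi_T\mid G]=\E_y[Zf]\ge\E_y[\chi Zf].
\]
We expand in the signs outside $E$. For a function $h$ of the signs and $F\subseteq G\setminus E$, write $h^{[F]}=\E_y[y^Fh\mid y_E]$, so that $h=\sum_Fh^{[F]}y^F$.

\emph{High degrees.} Let $d_i=\lceil\sigma\log^{2i}n\rceil$, so that $\sum_id_i\le M$. Let $\tilde f_i=\sum_{|F|\le d_i}f_i^{[F]}y^F$ and $\tilde f=\prod_i\tilde f_i$. Counting terms gives $|\tilde f_i|\le n^{d_i}$.

By the form of $\varphi$, the function $f_i$ is obtained from a $[0,1]$-valued function by resampling each block $y_a$ independently with probability $\xi$ and averaging. This multiplies every Fourier coefficient of degree more than $d_i$ by at most $(1-\xi)^{d_i/k}$. Hence $\|f_i-\tilde f_i\|_2\le(1-\xi)^{d_i/k}$. Now replace $f_1,f_2,\dots$ by their truncations, in this order. The signs of each single player are uniform under the density $Z$, so
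\[
\E_y\big[Z\,|f-\tilde f|\big]\le\sum_in^{d_1+\dots+d_{i-1}}(1-\xi)^{d_i/k}\le2^{-2\sigma}.
\]

\emph{Low degrees.} By Plancherel's identity in the signs outside $E$,
\[
\E_y[\chi Z\tilde f]=\sum_{\substack{F\subseteq G\setminus E\\|F_i|\le d_i\text{ for all }i}}\E_y\big[\chi\,Z^{[F]}f^{[F]}\big].
\]
The term $F=\emptyset$ equals $\E_y[\chi Z_Ef]\ge(1-\tau)\E_y[\chi f]$. For $F\ne\emptyset$, the coefficient $Z^{[F]}$ vanishes unless $F$ has even degree at every node outside $U_T$. In that case $F$ is thin by Lemma~\ref{lem:closure}(3). Since $Z\ge0$, we have $\chi|Z^{[F]}|\le\chi Z_E\le2$. Also $\|f^{[F]}\|_1\le\|\partial_Ff\|_1$. Altogether,
\begin{equation}\label{eq:final}
\P_\yes[\Pi_T\mid G]\ge(1-\tau)\E_y[\chi f]-2\sum_{\substack{F\subseteq G\setminus H_T\text{ thin}\\|F|\le M}}\ \prod_i\|\partial_{F_i}f_i\|_1-2^{-2\sigma}.
\end{equation}

Let $\mathcal S$ be any set of pairs $(G,\Pi_T)$. Multiply~\eqref{eq:final} by the probability of $G$, which is the same in both cases, and sum over the pairs in $\mathcal S$ with $G$ sparse and $\Pi_T$ light. By Lemmas~\ref{lem:typical}, \ref{lem:expose} and~\ref{lem:ratio}, the first term contributes at least $\P[\mathcal S]-o(1)$. By Lemma~\ref{lem:thin} and $B_i\le P_i$, the second term costs at most $2\sum_{\ell\ge1}n^{-\gamma\ell}=o(1)$. There are at most $2^\sigma$ light transcripts, so the third costs at most $2^{-\sigma}$. Thus $\P_\yes[\mathcal S]\ge\P[\mathcal S]-o(1)$ uniformly in $\mathcal S$, which proves the theorem.
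\end{proof}

\appendix

\section{Some Basic Lemmas}\label{app:basic}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Within a set of at most $2\ell$ nodes, there are at most $2^{2k\ell}$ ways to choose the slots, and at most $(2\ell)^\ell$ ways to assign variables to them. The number of sets of $v$ nodes is at most $(Kn)^v/v!\le e^\ell(Kn/\ell)^v$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:typical}]
If $G$ is not sparse, then some $v\le2M$ nodes contain $\ell=\lfloor(1+\rho/2)v\rfloor+1\le2v$ edges of $G$. A given edge set of size $\ell$ lies in $G$ with probability at most $(2/n)^\ell$. By Lemma~\ref{lem:count}, the probability of failure is at most
\[
\sum_{1\le v\le2M}C^\ell(\ell/n)^{\ell-v}\le\sum_{v\ge1}\big(C(4M/n)^{\rho/2}\big)^v=o(1).
\]

For the second claim, run breadth-first search in the active graph from a variable. Let $N_j$ be the number of variables at distance $2j$. For each of them and each player, reveal the factor of that player containing it, if there is one. While $o(n)$ variables have been examined, this yields a new active factor with conditional probability at most $(1+o(1))\pi/2$. So $N_{j+1}$ is stochastically dominated by $(k-1)\,\mathrm{Bin}(KN_j,(1+o(1))\pi/2)$, whose mean is $(q+o(1))N_j$. Since $g^2>q$, the Chernoff bound and induction give $N_j\le g^{2j}\log^2n$ for all $j$ with $g^{2j}\le M$, except with probability $2^{-\Omega(\log^2n)}$. Take a union bound over the starting variable. As $g>1$ and all degrees are bounded, the bound on balls follows.
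\end{proof}

\section{A Matching Protocol}\label{app:sharp}

The protocol is a collision test in the style of~\cite{GR}.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $\theta=\theta(q,\lambda)$; we may assume $\theta+\delta<1$. Let $d=(K-2)\pi/2=q(1-2/K)$, and choose an integer $r$ with $Q=d^r=\Theta(n^{\theta+\delta/2})$. For large $K$, we have $d\lambda^2>1$ and $Q\lambda^{2r}\ge n^{1/2+2\varepsilon}$ for some constant $\varepsilon>0$. Put $\varrho=\E_\kappa[z_1z_2]$ in the yes case and $\varrho=0$ in the no case.

View the active factors of the first $K-1$ players as the edges of a multigraph on $[n]$. Consider $O(\log n)$ pairs of vertices, each assigned to a player so that intersecting pairs have different players. Given $x$, all of them are edges with probability
\[
(1+o(1))\prod_{uv}\frac{\pi}{2n}(1+\varrho x_ux_v),
\]
where the first factor does not depend on $x$. Let $h_v$ be the number of simple paths of length $r$ from vertex $1$ to $v$, and let $Y=x_1\sum_vh_vx_v$. In both cases, the expected number of simple paths of length at most $r$ from vertex $1$ is $O(Q)$. In the yes case, $|\E Y|=\Theta(Q\lambda^r)$.

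For second moments, consider two paths of length $r$ from vertex $1$, and let $j$ be the dimension of the cycle space of their union. If $j=0$, the paths share a prefix and then stay apart for some number $i$ of steps. These pairs contribute $O(\sum_{i\le r}d^{r+i}\lambda^{2i})=O(Q^2\lambda^{2r})$ to $\E Y^2$, and $O(Q)$ to $\E\sum_vh_v^2$. If $j\ge1$, the second path leaves the first at most $j+1$ times, so the union has one of $r^{O(j)}$ shapes. Each shape occurs at most $C^jQ^2n^{-j}$ times in expectation. So these pairs contribute at most $Q^2\plog/n$ to either quantity. Since $\lambda^{2r}\ge n^{-1/2}$, we conclude that $\E\sum_vh_v^2=O(Q)$ in both cases, and that $\E Y^2=O((\E Y)^2)$ in the yes case.

By the Paley--Zygmund inequality, $|Y|=\Omega(Q\lambda^r)$ with probability $\Omega(1)$ in the yes case. By Markov's inequality, in both cases the number of paths of length at most $r$ and the sum $\sum_vh_v^2$ are w.h.p.\ at most $Q\log n$. The first $K-1$ players announce the ball of radius $r$ around vertex $1$, aborting if it has more than $Q\log n$ vertices. This takes $Q\plog$ bits and determines $h$.

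The last player computes $N=\sum h_uh_v$, where the sum is over that player's active factors $uv$. Given $x$ and $h$,
\[
\E N=\frac{\pi m}{n(n-1)}\Big(\big({\textstyle\sum_vh_v}\big)^2-{\textstyle\sum_vh_v^2}+\varrho\big(Y^2-{\textstyle\sum_vh_v^2}\big)\Big).
\]
The contributions of the $m$ factors are nonnegative. For two distinct factors, the expectation of the product is at most $1+O(1/n)$ times the product of the expectations. So, on the likely event above,
\[
\operatorname{Var}N=O\Big(\big({\textstyle\sum_vh_v^2}\big)^2/n+(\E N)^2/n\Big)\le Q^2\plog/n .
\]
When $|Y|=\Omega(Q\lambda^r)$, the term containing $\varrho$ shifts the mean by $\Omega(Q^2\lambda^{2r}/n)=\Omega(n^{2\varepsilon}Q/\sqrt n)$. The player answers ``yes'' if $N$ differs from its no-case mean by more than $n^\varepsilon Q/\sqrt n$. By Chebyshev's inequality, this happens with probability $o(1)$ in the no case and $\Omega(1)$ in the yes case.
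\end{proof}

\end{document}
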